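\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Short Geodesics and Minimal Foliations of Hyperbolic Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that no hyperbolic three-manifold is foliated, even locally, by closed minimal surfaces. We prove this for every complete hyperbolic three-manifold with a cusp or a short closed geodesic, where ``short'' depends only on the genus of the surfaces. Nothing is assumed about the rotation angle of the geodesic or about the volume. The result follows from a compactness theorem: for each topological type of leaf, the moduli space of minimal foliations is compact, and the area of the leaves takes finitely many values on it.
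\end{abstract}

\maketitle

\section{Introduction}

Every quasi-Fuchsian manifold, and every closed hyperbolic three-manifold that fibers over the circle, contains a least area surface homotopic to the fiber \cite{SY79,SU82}. It need not be the only minimal surface in its class: Huang and Wang \cite{HW15} constructed quasi-Fuchsian manifolds with arbitrarily many. Anderson \cite{And83} showed that the stable ones are finite in number in the quasi-Fuchsian case. As in Tomi's work on Plateau's problem \cite{Tom73}, the key is real analyticity. A closed stable minimal surface is either isolated or belongs to a one-parameter family of minimal surfaces. So the basic question in counting stable minimal surfaces is whether such families exist.

\emph{All surfaces and three-manifolds in this paper are connected and oriented.} A \emph{minimal foliation of genus $g$} is a one-parameter family of disjoint closed minimal surfaces of genus $g$, continuous in the smooth topology. It need not fill the manifold. Its leaves carry positive Jacobi fields, so they are stable.

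Anderson conjectured that hyperbolic three-manifolds contain no one-parameter families of closed minimal surfaces. Hass and Thurston conjectured in particular that the fibers of a hyperbolic mapping torus are never all minimal. See \cite{WW20,HLS23} for these conjectures. Hass \cite{Has15} gave the first mapping tori with no minimal fibration. Huang and Wang \cite{HW19} excluded minimal fibrations when there is a short geodesic whose complex length $\ell+i\theta$ has $|\theta|/\sqrt\ell$ above an explicit constant. Wolf and Wu \cite{WW20} excluded families that move by a local geometric flow. The obstructions in \cite{Has15,HW19} come from a single strongly twisted Margulis tube. We show that every short geodesic is an obstruction.

\begin{theorem}\label{main}
For each $g\ge2$ there is $\varepsilon_g>0$ with the following property. Let $M$ be a complete hyperbolic three-manifold whose injectivity radius is less than $\varepsilon_g$ at some point. Then every closed immersed stable minimal surface of genus $g$ in $M$ is isolated. In particular $M$ contains no minimal foliation of genus $g$. If $M$ is closed, it contains only finitely many immersed stable minimal surfaces of genus $g$.
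\end{theorem}

By Minsky's theorem \cite{Min00}, this applies to a mapping torus as soon as the invariant laminations of the monodromy have a large coefficient in any proper subsurface. The theorem cannot be proved by looking at the thin part alone. A rank one cusp, which is a limit of Margulis tubes, is itself foliated by minimal annuli.

Theorem \ref{main} follows from a statement about all minimal foliations at once. For a surface $S$ of finite type, let $\cZ(S)$ be the space of marked stable minimal surfaces of type $S$ and finite area that are not isolated in their ambient hyperbolic structure. The precise definition is in \S2.2. It contains the leaves of all minimal foliations, in complete or incomplete manifolds. Let $\Mod(S)$ be the pure mapping class group.

\begin{theorem}\label{compact}
For every $S$ with $\chi(S)<0$, the space $\cZ(S)/\Mod(S)$ is compact, and the area takes only finitely many values on it.
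\end{theorem}

\begin{cor}\label{cor}
Fix $g\ge 2$.
\begin{enumerate}
\item Consider the fiber groups of closed hyperbolic three-manifolds fibered by minimal surfaces of genus $g$. Apart from finitely many conjugacy classes, each lies on a nonconstant real-analytic curve of doubly degenerate groups.
\item Let $\varphi$ be pseudo-Anosov in genus $g$, with mapping torus of injectivity radius less than $\varepsilon_g$. For any marked Riemann surface $R$, the number of minimal surfaces homotopic to the fiber in the quasi-Fuchsian manifold $Q(\varphi^{-n}R,\varphi^nR)$ tends to infinity with $n$.
\end{enumerate}
\end{cor}

The passage from an isolated fiber to (2) is known; see \cite{KS07}. We do not prove the full conjecture for foliations, which says that $\cZ(S)$ is empty for closed $S$. Nor can we exclude the curves in (1). What remains open is the case of manifolds of bounded geometry in which the least area of the fiber is one of finitely many numbers. Our constant $\varepsilon_g$ is not effective.

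\subsection*{Outline of the proof}
Moving from leaf to leaf is a flow on $\cZ(S)$ that preserves holonomy and area. We induct on the complexity of $S$. If compactness fails, we find one orbit along which a multicurve with parabolic holonomy is pinched. Its leaves consist of thick pieces joined by catenoidal necks. A neck of width $y$ pulls on the adjacent pieces with a force of order $y^{-2}$, which decays polynomially in time. On the other hand, deformations of the pieces grow or decay exponentially. To make these rates contradict each other, we show that the pinching leaves lie in finitely many families definable in an o-minimal structure. This uses the integrability of the Gauss equation. A quantitative Sard lemma then finishes the proof.

\subsection*{Plan of the paper}
Section 2 introduces the spaces of minimal surfaces, the flow, and definable sets. In \S3.1 we prove the exponential dichotomy, and in \S3.2 we find the pinching orbit. The necks are analyzed in \S3.3 and the definable families are built in \S3.4. In \S3.5 we prove the results above.

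\section{Preliminaries}

We use coordinates $(x+iy,h)$ on upper half-space. A parabolic element under discussion is normalized to be $x\mapsto x+1$.

\subsection{Equivariant minimal surfaces}
Let $S$ have finite type and $\chi(S)<0$. A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves. A \emph{minimal surface of type $S$} is a minimal immersion $F:\widetilde S\to\H^3$, equivariant under a \emph{holonomy} $\rho:\pi_1S\to\mathrm{PSL}_2(\C)$, whose induced metric on $S$ is complete and of finite area. We work up to isotopy and orientation preserving isometry. We do not assume that $\rho$ is discrete.

In a conformal coordinate the metric is $e^{2u}|d\zeta|^2$ and the second fundamental form is $A=\operatorname{Re}(q\,d\zeta^2)$, where $q$ is holomorphic and
\begin{equation}\label{gauss}
\Delta u=e^{2u}+|q|^2e^{-2u}.
\end{equation}
Conversely, such data determine $F$. The surface is \emph{stable} if
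\[
\int|\nabla\psi|^2+(2e^{2u}-2|q|^2e^{-2u})\psi^2\ge0
\]
for all compactly supported $\psi$. Stability passes to covers, so Schoen's estimate \cite{Sch83} gives $|A|\le C_0$ for a universal $C_0\ge2$. Let $\cS(S)$ be the set of minimal surfaces of type $S$ with $|A|\le2C_0$.

We recall some standard consequences of this bound. The curvature is negatively pinched. By the Schwarz lemma the metric is uniformly bi-Lipschitz to the conformal hyperbolic metric, and elliptic estimates bound all derivatives. At a puncture $q$ has at most a simple pole. Deep in a cusp, $|A|$ is uniformly small and the ratio of the two metrics is uniformly close to $1$. The holonomy of a short geodesic loop moves its base point by a distance comparable to the length of the loop, and is close to the identity in a frame at that point. In particular peripheral elements are parabolic.

The holonomy is nonelementary. Otherwise, after passing to a double cover, it fixes a point of $\overline{\H^3}$. Let $b$ be the corresponding Busemann function, or $\log\cosh$ of the distance. Then $db$ descends to the surface, $|db|\le1$ and $\Delta b\ge1$, contradicting Stokes' theorem. Stokes' theorem also applies to $\sqrt{1+d^2}$, where $d$ is the distance between two equivariant harmonic maps. It shows that a point of $\cS(S)$ is determined by its conformal structure and holonomy.

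We therefore regard $\cS(S)$ as a subset of the product $\cP(S)$ of Teichm\"uller space $\cT(S)$ and the character variety. It is proper over $\cT(S)$, and convergence in it is smooth convergence on compact sets. By Mumford's criterion, a closed invariant subset is cocompact if and only if the lengths $\ell(\gamma)$ of curves are bounded below on it. Fix a proper $\Mod(S)$-invariant metric on $\cP(S)$.

Let $\cX(S)$ be the manifold of conjugacy classes of nonelementary representations with parabolic peripheral elements. Its tangent vectors are the classes in $H^1(S,\mathfrak{sl}_2\C)$ that vanish on the cusps. Fix a continuous invariant family of norms on $T_\rho\cX(S)$, parametrized by $\cT(S)\times\cX(S)$.

A \emph{piece} is a component $Y$ of the complement of a multicurve, regarded as a punctured surface. Define a continuous map $P_Y:\cS(S)\to\cP(Y)$ by cutting along the hyperbolic geodesics $\partial Y$, attaching half-infinite cylinders, and restricting the holonomy. Suppose $\ell(\partial Y)\to0$ along a sequence. Then $P_Y$ is bounded modulo $\Mod(Y)$ exactly when the curves in $Y$ have lengths bounded below. In that case, after changing markings, a subsequence converges smoothly on compact subsets of $Y$ to a point of $\cS(Y)$, which is also the limit of $P_Y$. This is Deligne--Mumford compactness together with the estimates above. Stability passes to the limit.

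\subsection{The space of leaves}
Let $\cZ(S)$ be the set of stable $\Sigma\in\cS(S)$ that are not isolated among points of $\cS(S)$ with the same holonomy. The next lemma is the argument of \cite{Tom73,And83}, with parameters and cusps.

\begin{lem}\label{chart}
Let $\Sigma$ be stable, with holonomy $\rho_0$. Either holonomy is a homeomorphism from a neighborhood of $\Sigma$ onto an open subset of $\cX(S)$, or the following holds. There is an analytic family of $\rho$-equivariant immersions, parametrized by $(\rho,s)$ near $(\rho_0,0)\in\cX(S)\times\R$, with analytic area $\cA(\rho,s)$. Near $\Sigma$,
\[
\cS(S)=\{\partial_s\cA=0\},\qquad \cZ(S)=V\times(-s_0,s_0),
\]
where $V$ is the analytic set of those $\rho$ for which $\cA(\rho,\cdot)$ is constant. For $\rho\in V$, the normal speed in $s$ is a bounded positive Jacobi field.
\end{lem}

\begin{proof}
Let $D:\widetilde S\times(-r,r)\to\H^3$ be the normal exponential map. We deform it to $\rho$-equivariant maps $D_\rho$, analytic in $\rho$. Over each cusp use $D$ followed by an isometry that conjugates the peripheral holonomies. Over each of finitely many disks covering the rest of $S$, use $D$ on one lift. Extend equivariantly, and average with a partition of unity in the hyperboloid model. The mean curvature $\mathcal H(\rho,\psi)$ of $D_\rho(\operatorname{graph}\psi)$ is then analytic as a map of $\rho$ and $\psi\in C^{2,\alpha}$ into $C^\alpha$. Here we use uniform H\"older norms on $\widetilde S$.

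Every surface near $\Sigma$ is such a graph with $\psi$ small. This needs proof only in a cusp. There $h$ is comparable to the reciprocal of the injectivity radius and $|dy|\le h$, so $(y-c)/h$ is bounded for each constant $c$. This function satisfies $\Delta v=2v$. By the maximum principle, $y$ lies between its extreme values on the boundary of the cusp. So at height $h$ both surfaces are within $O(1/h)$ of one vertical plane, and the derivative bounds give the claim.

The linearization $\Delta+|A|^2-2$ is a compact perturbation of the isomorphism $\Delta-2$. If it is injective, the first alternative holds. Otherwise its kernel lies in $H^1$, because the area is finite. By stability it is spanned by a positive function $f_0$. The analytic implicit function theorem solves
\[
\mathcal H(\rho,\psi)=\Phi f_0,\qquad \int\psi f_0=s
\]
for $\psi$ and $\Phi\in\R$. By the first variation formula, $\partial_s\cA$ is a nowhere vanishing multiple of $\Phi$.

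For each $\rho$, the zeros of $\Phi(\rho,\cdot)$ are isolated unless $\rho\in V$. If $\rho\in V$, the normal speed is a nonzero bounded Jacobi field. The second eigenvalue of the stability form remains positive near $\Sigma$. So this field is a first eigenfunction, and the surface is stable.
\end{proof}

Thus $\cZ(S)$ is closed. Normalizing the positive Jacobi field $f$ by $\sup f=1$ gives a continuous flow $\Sigma_t$ on it, which preserves holonomy and area. The length of a closed geodesic of $\Sigma_t$ satisfies
\begin{equation}\label{length}
\frac d{dt}\ell_t(\gamma)=-\int_\gamma fA(\gamma',\gamma').
\end{equation}
So $\log\ell_t(\gamma)$ is uniformly Lipschitz, and the flow is complete. Replacing $A$ by $-A$ reverses it.

For $X\in T_\rho\cX(S)$, let $\xi_t(X)=d_\rho\cA(X)$ at $\Sigma_t$. By minimality, it can be computed from any equivariant variation of $F$ that induces $X$ and is a Killing field on each cusp. Put
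\[
\cK=\{X\in T_\rho\cX(S):\ \xi_t(X)\text{ is independent of }t\}.
\]
This is one vector space attached to the whole orbit. Since $\xi_t(X)$ is analytic in each local parameter $s$, it is constant as soon as it is constant on an interval. Hence
\begin{equation}\label{tangent}
\text{the velocity of any $C^1$ path in $V$ through $\rho$ lies in }\cK.
\end{equation}

\begin{lem}\label{complete}
Suppose that an entire orbit is precompact modulo $\Mod(S)$. Then $\rho$ is discrete and faithful, and the $\Sigma_t$ foliate $\H^3/\rho(\pi_1S)$. Moreover $\ell_t(\gamma)$ is unbounded for every curve $\gamma$.
\end{lem}

\begin{proof}
The leaves fit together into a hyperbolic manifold $N\cong S\times\R$ with $|dt|=1/f$. In the cusps the injectivity radius of the leaves is comparable to $1/h$. So it stays bounded below along a path of finite length in $N$. By precompactness $f$ does too, and $t$ is bounded on the path. Thus $N$ is complete.

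Away from the cusps of the leaves, $N$ has injectivity radius bounded below. By the Margulis lemma, $\rho(\gamma)$ is therefore loxodromic. Loops of bounded length homotopic to $\gamma$ then lie in a compact subset of $N$, on which $t$ is bounded.
\end{proof}

\subsection{Definable sets}
\emph{Definable} means definable in $\R_{\mathrm{an},\exp}$, the real field with $\exp$ and the restrictions of analytic functions to compact boxes. This structure is o-minimal \cite{DM94}. We use $C^1$ cell decomposition, definable choice, and uniform finiteness in definable families \cite{vdD98}. The following is a form of Yomdin's quantitative Sard theorem \cite{Yom83}.

\begin{lem}\label{sard}
Let $\cB$ be a $C^1$ cell, and let $\pi,r,c$ be definable $C^1$ maps from $\cB$ to Euclidean spaces, with $r$ bounded. There is $C$ such that the following holds for every value $p$, unit vector $w$ and $\Lambda>0$. Consider the points of $\pi^{-1}(p)$ at which
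\[
|\langle w,dc(X)\rangle|\le\Lambda|dr(X)|\qquad\text{for all }X\in T\cB\cap\ker d\pi .
\]
The values of $\langle w,c\rangle$ at these points form at most $C$ intervals or points, of total length at most $C\Lambda$.
\end{lem}

\begin{proof}
Choose such a point $x(v)$ for each value $v$, definably in $(v,p,w,\Lambda)$. Apart from boundedly many points, the set of values splits into boundedly many intervals on which $x(v)$ is $C^1$ and the coordinates of $r(x(v))$ are monotone. So the path $r(x(v))$ has bounded total length. Its speed is at least $1/\Lambda$.
\end{proof}

\section{Main Argument}

\subsection{Exponential dichotomy}
Throughout this subsection we assume that $\cZ(Y)/\Mod(Y)$ is compact. The next lemma is an infinitesimal version of inflexibility; compare \cite{McM96,Kap98}.

\begin{lem}\label{inflex}
If the norm of $X\in T_\rho\cX(Y)$ is bounded along an entire orbit in $\cZ(Y)$, then $X=0$.
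\end{lem}

\begin{proof}
Let $N$ be the complete manifold of Lemma \ref{complete}. We use one-forms with values in the flat bundle of Killing fields. The Matsushima--Murakami formula (see \cite{HK98}) gives
\begin{equation}\label{gap}
\|\beta\|^2\le C\big(\|d\beta\|^2+\|d^*\beta\|^2\big)
\end{equation}
for such $L^2$ forms on a complete hyperbolic three-manifold.

The slabs $\{|t-k|\le2\}$, $k\in\mathbb Z$, have bounded volume. With their cusps removed they form a precompact family. So on these slabs $X$ has uniformly bounded closed representatives $\omega_k$ that vanish in the cusps. On overlaps, $\omega_{k+1}-\omega_k=d\phi_k$. The section $\phi_k$ is unique since $\rho$ is nonelementary, and by compactness it is uniformly bounded outside the cusps. In a cusp it is a horizontal translation field, so $|\phi_k|\le C/h$. There we also have $f\ge1/(Ch)$, by the maximum principle, since $\Delta f\le2f$ and $\Delta h^{-1}=2h^{-1}$.

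Let $\chi$ be a smooth step from $0$ to $1$ inside $(0,1)$. Define $\omega=\omega_k+d(\chi(t-k)\phi_k)$ for $k\le t\le k+1$. This is a bounded closed form representing $X$, and $dt\wedge\omega=0$ in the cusps.

Let $\psi_T(t)$ be a cutoff equal to $1$ on $[-T,T]$ and $0$ outside $[-T-1,T+1]$. Then $\psi_T\omega\in L^2$, and $\|d(\psi_T\omega)\|$ is bounded independently of $T$. By \eqref{gap} the Laplacian on one-forms is invertible. The form
\[
\beta_T=\psi_T\omega-dd^*\Delta^{-1}(\psi_T\omega)
\]
is coclosed, so \eqref{gap} bounds its norm uniformly. On $\{|t|<T\}$ it is closed and represents $X$. A subsequence converges to a closed and coclosed $L^2$ representative of $X$, which vanishes by \eqref{gap}.
\end{proof}

Consider a path in $\cT(Y)\times\{\rho\}$ with parameter $n\ge0$, and let $|\cdot|_n$ be the corresponding norms on $T_\rho\cX(Y)$. We say that the path is \emph{asymptotic to $\cZ(Y)$} if every sequence of its time shifts by $n_k\to\infty$ subconverges, modulo $\Mod(Y)$ and locally uniformly, to an entire orbit with a bi-Lipschitz parametrization.

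\begin{lem}\label{dich}
For such a path there are $C,\mu>0$ and a linear splitting $X=X^s+X^u$ such that
\begin{equation}\label{ed}
|X^s|_{n}\le Ce^{-\mu(n-k)}|X|_k,\qquad |X^u|_k\le Ce^{-\mu(n-k)}|X|_n\qquad(0\le k\le n).
\end{equation}
\end{lem}

\begin{proof}
The norms change by bounded factors in unit time. There is $m$ such that $|X|_n\le\frac12\max_{|k-n|\le m}|X|_k$ for all $X$ and all $n\ge m$. Otherwise a limit would contradict Lemma \ref{inflex}. These two properties, bounded growth and uniform noncriticality, imply an exponential dichotomy on the half-line \cite[Lecture 2]{Cop78}.
\end{proof}

\subsection{A pinching orbit}

\begin{pro}\label{escape}
Suppose that $\cZ(Y)$ is cocompact for every proper piece $Y$ of $S$, but $\cZ(S)$ is not. Then there are an orbit $\Sigma_t$ and a nonempty multicurve $\Gamma$ with parabolic holonomy such that, as $t\to+\infty$, the lengths of the curves of $\Gamma$ tend to zero and the lengths of all other curves are uniformly bounded below.
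\end{pro}

\begin{proof}
We start with an observation.

$(*)$ \emph{Take a sequence of orbit segments on which $\ell(\partial Y)\to0$ uniformly. Suppose their images under $P_Y$ lie in a cocompact set and have diameters bounded below. Then the images accumulate on $\cZ(Y)$ modulo $\Mod(Y)$.}

Indeed, after changing markings, subsegments of a fixed diameter subconverge to a nontrivial continuum of stable surfaces of type $Y$ with a single holonomy.

Choose $\Sigma^k\in\cZ(S)$ that pinch a nonempty multicurve $\Gamma$ and converge on each piece $Y$ to some $\Sigma^Y$. The set $\mathcal C_Y=\cZ(Y)\cup\Mod(Y)\Sigma^Y$ is cocompact. Write $\ell(\Gamma)$ for the largest length of a curve of $\Gamma$. By $(*)$, if $\varepsilon$ is small, then $P_Y$ cannot pass from distance $1$ to distance $2$ from $\mathcal C_Y$ along a segment with $\ell(\Gamma)\le\varepsilon$. Hence for large $k$, all curves outside $\Gamma$ have lengths uniformly bounded below on $\Sigma^k_t$, up to the first time $T_k\in(0,\infty]$ at which $\ell(\Gamma)=\varepsilon$. We also take $\varepsilon$ smaller than the length of every curve on every member of $\cZ(Y')$, for all proper pieces $Y'$.

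We claim that some orbit has the following property:

$(**)$ \emph{for all $t\ge0$ we have $\ell_t(\Gamma)\le\varepsilon$, and all other lengths are uniformly bounded below.}

This is clear if $T_k=\infty$ for some large $k$. Otherwise choose a subsequence and times $t_k\le T_k$ at which as many curves of $\Gamma$ as possible have lengths bounded away from zero. There is at least one such curve, so $t_k\to\infty$ by \eqref{length}. Let $\Gamma'$ consist of the remaining curves.

Suppose $\Gamma'\ne\emptyset$. Go back from $t_k$ until some $\gamma\in\Gamma\setminus\Gamma'$ first loses half of its length. By maximality, $\ell(\Gamma')\to0$ uniformly on these segments. Let $Y'$ be the component of $S\setminus\Gamma'$ containing $\gamma$. The images under $P_{Y'}$ lie in a cocompact set. Their diameters are bounded below, because $\ell(\gamma)$ changes by a factor $2$. By $(*)$, some member of $\cZ(Y')$ has a curve of length at most $\varepsilon$, a contradiction.

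So $\Gamma'=\emptyset$, and $\Sigma^k_{t_k}$ subconverges in $\cZ(S)$ after changing markings. The backward orbit of the limit, with time reversed, satisfies $(**)$.

On this orbit some curve of $\Gamma$ has $\liminf\ell_t=0$. Otherwise a limit as $t\to\infty$ would contradict Lemma \ref{complete}. Any such curve $\gamma$ is parabolic, since its holonomy does not depend on $t$.

Finally, $|A(\gamma',\gamma')|\ge\frac12$ along any sufficiently short geodesic with parabolic holonomy. Indeed this quantity is the curvature in $\H^3$ of a lift. As the length tends to zero, the lifts subconverge smoothly to an orbit of a unipotent one-parameter group, which is a horocycle. By \eqref{length}, $\ell_t(\gamma)$ has no critical points while it is small. Hence $\liminf\ell_t(\gamma)=0$ implies $\ell_t(\gamma)\to0$. Replace $\Gamma$ by the set of these curves.
\end{proof}

\subsection{Catenoidal necks}
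Consider the cylinder $\{\zeta=x+i\eta:\ x\in\R/\mathbb Z,\ 0\le\eta\le L\}$. Let $|\tau|=e^{-2\pi L}$, $z_-=e^{2\pi i\zeta}$ and $z_+=\tau/z_-$. For a large fixed $H$ we study \eqref{gauss} with data
\begin{equation}\label{data}
q=L^{-2}b+H^{-2}\big(q_-(z_-)+q_+(z_+)\big),\qquad u=v_\pm-\log H\ \text{ on }|z_\pm|=1 .
\end{equation}
Here $b\in\C$, the $q_\pm$ are power series without constant term, and the $v_\pm$ are real functions. We measure functions in the Wiener norm, the sum of the norms of the Fourier coefficients.

First take $q$ equal to a constant $b$, and $u$ depending only on $\eta$. Then $\mathsf h=e^{-u}$ satisfies
\[
\mathsf h'^2=1+E\mathsf h^2-|b|^2\mathsf h^4
\]
for a constant $E$. We require $0$ and $1$ to be consecutive zeros of $\mathsf h$. For $E=0$ this fixes $|b|=b_*$. When $|b|=1$ and $E=\kappa^2-\kappa^{-2}$, the distance between zeros is $2\int_0^{\pi/2}(\kappa^2\sin^2\vartheta+\kappa^{-2})^{-1/2}d\vartheta$, whose derivative at $\kappa=1$ is positive. By scaling, for $b$ near $\pm b_*$ we obtain an analytic family $\mathsf h_b$, with $dE/d|b|\neq0$. For $b=\pm b_*$, rescaling the coordinate by $\sigma>0$ gives the \emph{parabolic catenoid}
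\begin{equation}\label{cat}
(x+iy(\eta),h(\eta)),\qquad h=\sigma^{-1}\mathsf h_{b_*}(\sigma\eta+\mathrm{const}),\qquad y'=\pm b_*\sigma^2h^2 .
\end{equation}
The \emph{flux} of a neck with parabolic holonomy is the number $a\in\C$ for which $\langle a,v\rangle$ is the flux of the horizontal Killing field $v\in\C$ through a core circle, in the direction of increasing $\eta$.

Let $\mathbf e(L)$ be a sufficiently long finite list of the functions $L^{-i}\log^jL$ ($i\ge1$) and $L^i\log^jL\;e^{-2\pi L}$. All of them tend to zero. We call a quantity \emph{tame} if it is a real-analytic function of the data, of $\arg\tau$ and of a variable $\mathbf e$ near $0$, evaluated at $\mathbf e=\mathbf e(L)$.

\begin{lem}\label{neck}
Let $\delta$ be small, then $H$ large, then $L$ large. For $(b,q_\pm,v_\pm)$ within $\delta$ of $(b_*,0,0)$ or $(-b_*,0,0)$, there is a solution $u$ of \eqref{gauss}, \eqref{data} with the following properties.
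\begin{enumerate}
\item $|q|e^{-2u}\le1+O(\delta)$, and $u$ is the unique stable solution.
\item The restrictions of $u$ to $\eta=1$ and $\eta=L-1$ are tame, with values in $C^3$. The transport of frames from $z_-=1$ to $z_+=1$ is represented in $\mathrm{PGL}_2(\C)$ by a tame matrix.
\item If the holonomy is parabolic, the surface is $O(\delta)$-close in $C^1$ to a catenoid \eqref{cat}. The horizontal displacement between its ends is $\pm i\omega L+O(1)$, with $\omega>0$ universal. Its flux is $\pm ib_*L^{-2}+O(L^{-3})$, with the same sign.
\end{enumerate}
\end{lem}

We use the loop group method of \cite{DPW98,DIK14}. The idea of perturbing the potential of an invariant surface comes from the study of Delaunay ends \cite{KRS08}; see \cite{Tra21} for opening nodes by this method.

\begin{proof}
Let $\mathfrak A$ be the Wiener algebra of $2\times2$ matrix functions of $\lambda\in S^1$. Scalar factors will play no role. Put $W^\star(\lambda)=W(-1/\bar\lambda)^*$. Then $\mathfrak A=\mathfrak K\oplus\mathfrak B$, where $\mathfrak K=\{W^\star=-W\}$, and $\mathfrak B$ consists of the power series in $\lambda$ whose constant term is upper triangular with real diagonal. So every loop near $1$ factors analytically as a product of elements of the two corresponding groups. Set
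\begin{equation}\label{lax}
\mathsf U=\frac12\begin{pmatrix}u_\zeta&\lambda^{-1}e^u\\ qe^{-u}&-u_\zeta\end{pmatrix},\qquad
\mathsf V=-\mathsf U^\star=\frac12\begin{pmatrix}-u_{\bar\zeta}&-\bar qe^{-u}\\ \lambda e^u&u_{\bar\zeta}\end{pmatrix}.
\end{equation}
For holomorphic $q$, equation \eqref{gauss} is the integrability condition of $dG=G(\mathsf U\,d\zeta+\mathsf V\,d\bar\zeta)$. The surface is $GG^*$ at $\lambda=1$, in the Hermitian matrix model of $\H^3$.

\smallskip\noindent\textbf{Step 1: the invariant solution.}
Take parameters $\hat b$ near $\pm b_*$ and $m_\pm\in\R$ near $0$. Put $h_\pm=He^{-m_\pm}$, $\sigma=(L+h_-+h_+)^{-1}$, and
\[
e^{-u_0}=\sigma^{-1}\mathsf h_{\hat b}\big(\sigma(\eta+h_-)\big),\qquad q_0=\sigma^2\hat b .
\]
Let $G_0$ be the frame of this solution, normalized at the point $i\eta_*$ with $\sigma(\eta_*+h_-)=\frac12$. Let $D=(\mathsf U+\mathsf V)(i\eta_*)\in\mathfrak K$. The loop $D/\sigma$ is an analytic function of $\hat b$ alone, and direct computation gives
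\begin{equation}\label{det}
4\det (D/\sigma)\big|_{\lambda=1}=E-2i\im\hat b .
\end{equation}
By translation invariance, $e^{(\zeta-i\eta_*)D}=G_0B$ with $B$ depending only on $\eta$. Differentiating in $\bar\zeta$ and in $x$ gives
\[
B'=2i\mathsf VB,\qquad BDB^{-1}=\mathsf U+\mathsf V .
\]
Since $2i\mathsf V\in\mathfrak B$, the loop $B$ lies in the group of $\mathfrak B$.

In the variable $\sigma(\eta+h_-)$, the equation for $B$ depends only on $\hat b$ and $\lambda$. It has regular singular points at $0$ and $1$, with the constant exponents $\pm\frac12$. Let $B_\pm$ and $u_\pm$ be the values of $B$ and $u_0$ at the two ends of the cylinder. By the Frobenius expansion, $B_\pm$ and $B_\pm^{-1}$ have the form
\begin{equation}\label{frob}
L^{1/2}(\text{tame}+\text{tame}\cdot\log L),
\end{equation}
and $B^{\pm1}=O(L^{1/2}\log L)$ everywhere. Here and until Step 4, tameness refers to our auxiliary parameters. The loops $B_\pm DB_\pm^{-1}$ are tame and of size $O(1/H)$. The numbers $e^{u_\pm}$ are tame and equal $1/h_\pm$ at $\mathbf e=0$.

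\smallskip\noindent\textbf{Step 2: a perturbed potential.}
Write $\mathfrak A$-valued holomorphic functions on the cylinder as
\[
W=L^{-10}W_0+B_-^{-1}W_-(z_-)B_-+B_+^{-1}W_+(z_+)B_+,
\]
with $W_0$ constant and $W_\pm(0)=0$. In the coordinates $(W_0,W_-,W_+)$, multiplication is a bounded bilinear map that depends tamely on the parameters. Indeed, a product involving a constant term gains a factor $L^{-10}$. A product of terms from opposite ends is divisible by $z_-z_+=\tau$. By \eqref{frob}, these factors absorb all conjugations. At $\mathbf e=0$ only the products $W_-W'_-$ and $W_+W'_+$ survive.

Given small scalar series $p_{1\pm},p_{2\pm}$ without constant term, define $p$ by
\[
p_0=0,\qquad p_\pm=\frac{e^{u_\pm}}2\begin{pmatrix}0&\lambda^{-1}p_{1\pm}\\ p_{2\pm}&0\end{pmatrix}.
\]
We seek $W$ with $W_0=0$, and constants $k=L^{-10}k_0\in\mathfrak K$ and $\beta=L^{-10}\beta_0\in\mathfrak B$, such that
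\[
\Psi=e^{(\zeta-i\eta_*)(D+k)}(1+W)\quad\text{satisfies}\quad\Psi^{-1}\Psi_\zeta=D+p+\beta .
\]
This is the equation
\[
W_\zeta+[D,W]+k-\beta=p+Wp+W\beta-kW .
\]
Give $W_\pm$ one derivative in the Wiener norm. In our coordinates the left side is tame and uniformly invertible, because $B_\pm DB_\pm^{-1}$ is small. The implicit function theorem gives a tame solution $(W_\pm,k_0,\beta_0)$ of size $O(\|p_-\|+\|p_+\|)$.

\smallskip\noindent\textbf{Step 3: factorization.}
We have $\Psi=e^{x(D+k)}G_0(i\eta)\,\Theta B$, where
\[
\Theta=B\,e^{-i(\eta-\eta_*)D}e^{i(\eta-\eta_*)(D+k)}(1+W)B^{-1}.
\]
Since $\mathsf V=O(1/H)$, conjugation by $BB_-^{-1}$ has norm at most $e^{C\eta/H}$, and similarly at the other end. Therefore
\begin{equation}\label{theta}
\|\Theta-1\|\le C\delta\big(e^{-\pi\eta}+e^{-\pi(L-\eta)}\big)+L^{-7}.
\end{equation}
Factor $\Theta=\tilde G\tilde B$, and put
\[
G=e^{x(D+k)}G_0(i\eta)\tilde G=\Psi(\tilde BB)^{-1}.
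\]
The first expression shows that $G^{-1}dG$ is periodic and $\mathfrak K$-valued. The second determines its polar part at $\lambda=0$, and the lower left entry of its constant term. After a diagonal unitary gauge by the phase of $1+p_1$, where $p_1=p_{1-}+p_{1+}$, these agree with \eqref{lax} for
\begin{equation}\label{uq}
e^u=e^{u_0}\varrho\,|1+p_1|,\qquad q=(1+p_1)\big(q_0+e^{2u_-}p_{2-}+e^{2u_+}p_{2+}\big).
\end{equation}
Here $\varrho$ is the ratio of the diagonal entries of $\tilde B$ at $\lambda=0$. Flatness then determines the diagonal part, and gives \eqref{gauss}. On circles at a fixed distance from either end, $\Theta$ is tame. With \eqref{frob} this proves (2) in terms of the auxiliary parameters.

\smallskip\noindent\textbf{Step 4: matching the data.}
The map $(\hat b,m_\pm,p_{1\pm},p_{2\pm})\mapsto(b,v_\pm,q_\pm)$ is tame. By \eqref{uq}, at $\mathbf e=0$ it is
\[
b=\hat b,\qquad v_\pm=m_\pm+\log|1+p_{1\pm}|+O(1/H),\qquad q_\pm=e^{2m_\pm}(1+p_{1\pm})p_{2\pm}.
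\]
The error is $O(1/H)$ in $C^1$ on a ball independent of $H$. The leading map has invertible derivative at $m_\pm=0$, $p_{i\pm}=0$. So for large $H$ and small $\mathbf e$ there is a tame inverse on a ball of radius $\delta$ independent of $H$. This proves existence and (2).

The bound in (1) follows from \eqref{theta} and \eqref{uq}, since $b_*\mathsf h_{b_*}^2\le1$. Also $e^u\le C/\min(\eta,L-\eta)$, so $u$ is stable by Hardy's inequality. Stable solutions with given data are unique, as in \cite{Uhl83}. Indeed, the right side of \eqref{gauss} is strictly convex in $u$. If $u>u'$ somewhere for two solutions, then $(u-u')^+$ violates the stability of $u'$.

Finally, the holonomy is $e^{D+k}$ at $\lambda=1$. The right side of \eqref{det} is a local diffeomorphism in $\hat b$. So if the holonomy is parabolic, then $\hat b=\pm b_*+O(L^{-9})$. A conjugation within $O(L^{-9})$ of the identity makes the holonomy equal to that of the catenoid. By \eqref{frob}, the frames of the two surfaces then agree, up to rotation about the normal, within a constant times the right side of \eqref{theta}. Integrating \eqref{cat} gives the displacement, with $\omega=b_*\int_0^1\mathsf h_{b_*}^2$. Computing on the circle $\eta=\eta_*$ gives the flux $\pm ib_*\sigma^2+O(L^{-9})$. This proves (3).
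\end{proof}

\subsection{Definable families of pinching surfaces}
Let $\Sigma_t$ and $\Gamma=\{\gamma_j\}$ be as in Proposition \ref{escape}. Let $Y_j^\pm$ be the pieces on the two sides of $\gamma_j$; they may coincide. Let $\cX_\Gamma\subset\cX(S)$ consist of the representations that are parabolic on $\Gamma$ and nonelementary on each piece.

We use the following \emph{charts} on $\cX_\Gamma$. Normalize $\rho(\gamma_j)$. On each side choose an element of $\pi_1Y_j^\pm$ whose holonomy sends $\infty$ to a finite point $p_j^\pm$, and put $c_j=p_j^+-p_j^-$. The centralizer of a parabolic is $\C$. So the restrictions $\rho_Y$, ranging over small coordinate boxes, and the numbers $c_j\in\C$ are coordinates.

\begin{pro}\label{cells}
There are finitely many charts, and finitely many definable $C^1$ cells $\cB$ in them, with the following property. For every large $t$, after a change of marking that preserves $\Gamma$ and each piece:
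\begin{enumerate}
\item each $P_Y(\Sigma_t)$ lies in a fixed compact subset of $\cT(Y)\times\cX(Y)$;
\item the necks of $\Sigma_t$ are given by Lemma \ref{neck}, with bounded twisting;
\item the holonomy $\rho$ lies in one of the cells, and $T_\rho\cB\subset\cK$.
\end{enumerate}
\end{pro}

\begin{proof}
Take any sequence of times tending to infinity. After changing markings, a subsequence converges on each piece. Use plumbing coordinates $(\mathbf s,\tau_j)$ near the limiting nodal surface, in which $|z_\pm|=1$ are the horocycles of length $1/H$. After Dehn twists, we may assume that the $\arg\tau_j$ converge in $\R$. The quadratic differentials with at most simple poles at the punctures form a holomorphic vector bundle, which extends across $\tau_j=0$ \cite{Mas76}. For large $H$, the limits of the data $q_\pm,v_\pm$ of each neck have norm less than $\delta/2$.

We claim that each $b_j$ subconverges to $\pm b_*$. It is bounded, because $|q|\le Ce^{2u}\le CL^{-2}$ in the middle of the neck. Rescale the neck to height $1$. By comparison with the hyperbolic metric, the solutions subconverge to one that is independent of $x$ and blows up at both ends. The monodromy of \eqref{lax} around the middle circle is $1+L^{-1}\hat D+o(L^{-1})$, where $\hat D$ is $\mathsf U+\mathsf V$ for the limit. At $\lambda=1$ this monodromy is unipotent, so $\det\hat D=0$ there. By \eqref{det}, $E=0$ and $\lim b_j$ is real. This proves the claim. By stability, the necks are those of Lemma \ref{neck}.

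Let $S^0$ be the complement of the parts $1<\eta<L_j-1$ of the necks. Take as unknowns a conformal factor in $C^{2,\alpha}(S^0)$, relative to a reference metric with standard cusps, together with the finite-dimensional variables $\mathbf s$, $q$, $b_j$, $\arg\tau_j$ and $\mathbf e_j$. Impose three conditions:
\begin{itemize}
\item equation \eqref{gauss} holds on $S^0$;
\item the constant term of $q$ on the $j$th neck is $L_j^{-2}b_j$;
\item on $\partial S^0$, $u$ equals the solution of Lemma \ref{neck} whose data are read off on the circles $|z_\pm|=1$.
\end{itemize}
This system is real-analytic near the limit point, where $\mathbf e_j=0$. Its linearization in the conformal factor is a compact perturbation of the Dirichlet problem for $\Delta-2$, so it is Fredholm. By Lyapunov--Schmidt reduction, the nearby solutions form a finite-dimensional analytic set. Restrict to a compact box and impose $\mathbf e_j=\mathbf e(L_j)$. The result is definable.

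Each of its points gives a member of $\cS(S)$. Indeed, the solutions on $S^0$ and on a neck have the same boundary values on the overlap. There $|q|e^{-2u}<1$, so they agree by the maximum principle. The holonomy is a product of transports along $S^0$ and across necks, so it is definable by Lemma \ref{neck}(2). We obtain a definable set $\mathcal D$ of tuples $(\rho,\mathbf s,L_j,\arg\tau_j)$, which maps continuously and locally injectively to $\cS(S)$.

Every sequence with the same limit data eventually lies in $\mathcal D$. The possible limits form a compact set modulo changes of marking. So finitely many sets $\mathcal D$ suffice to contain a short orbit segment around each late $\Sigma_t$. This gives (1) and (2).

Decompose each $\mathcal D$ into $C^1$ cells compatibly with the projection to $\rho$, and let $\cB$ run over the base cells. A short orbit segment is an infinite subset of the fiber over its holonomy $\rho\in\cB$. So one of its points $\Sigma_{t'}$ lies in a cell with fibers of positive dimension over $\cB$. Every $\rho'\in\cB$ near $\rho$ is then the holonomy of an arc of minimal surfaces near $\Sigma_{t'}$. Thus $\cB\subset V$ near $\rho$, in the notation of Lemma \ref{chart}. Now (3) follows from \eqref{tangent}.
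\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[\bf Proof of Theorem \ref{compact}]
We prove compactness by induction on $\dim\cT(S)$. For the thrice-punctured sphere $q=0$, so $\cZ(S)$ is empty. Suppose compactness holds for all proper pieces of $S$ and fails for $S$. Take the orbit of Proposition \ref{escape}. Discard an initial segment, so that Proposition \ref{cells} supplies a marking, a chart and a cell for every $t\ge0$. Write $c_{j,t}$ for the resulting coordinate functions near the fixed holonomy $\rho$. Constants below may depend on the orbit.

\smallskip\noindent\textbf{Step 1: a clock for each piece.}
By Harnack's inequality, the values of $f$ on any fixed neighborhood of the thick part of $Y$ are comparable to one continuous function $f_Y(t)$. Put $n_Y(t)=\int_0^tf_Y$. With $n_Y$ as time, the normal speed is comparable to $1$ on such neighborhoods, and has bounded derivatives. In particular $P_Y(\Sigma_t)$ moves a bounded distance while $n_Y$ increases by $1$.

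If $n_Y\to\infty$, the time shifts of this path subconverge to paths of stable surfaces of type $Y$. These have constant holonomy, and normal speed comparable to $1$ on the thick part. By Lemma \ref{chart} they are entire orbits with bi-Lipschitz time. So the path is asymptotic to $\cZ(Y)$, and \eqref{ed} holds in the time $n_Y$. If $n_Y$ is bounded, \eqref{ed} holds trivially with $X^s=0$.

By Lemma \ref{neck}(3), the $j$th neck meets a fixed high horosphere in two graphs $y=y^\pm(x)$. Along them the surface is nearly vertical, with nearly opposite normals. Label the sides so that the width $y_j=\int_0^1(y^+-y^-)\,dx$ is positive. Let $a_j$ be the flux from $Y_j^-$ to $Y_j^+$. The same lemma gives $y_j\to\infty$ and
\begin{equation}\label{force}
c_{j,t}(\rho)=iy_j(t)+O(1),\qquad a_j(t)=i\,b_*\omega^2\,y_j(t)^{-2}+O(y_j(t)^{-3}).
\end{equation}
Since $f>0$, the two graphs move in opposite directions. As $y_j\to\infty$, they move apart, and
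\begin{equation}\label{speed}
y_j'\asymp n_{Y_j^+}'+n_{Y_j^-}' .
\end{equation}
So $\sum_Yn_Y\to\infty$. We reparametrize the orbit so that $t=\sum_Yn_Y$. Then $y_j\le C(1+t)$.

\smallskip\noindent\textbf{Step 2: the variation of area.}
For $X\in T_\rho\cX_\Gamma$, let $X_Y$ be its restriction to $Y$. Let $|X_Y|_t$ be the norm at $P_Y(\Sigma_t)$, and put $|X|_t=\sum_Y|X_Y|_t$. We claim that there are linear maps $\theta_j:T_\rho\cX_\Gamma\to\C$, independent of $t$, with
\begin{equation}\label{center}
|dc_{j,t}(X)-\theta_j(X)|\le C\big(|X_{Y_j^+}|_t+|X_{Y_j^-}|_t\big).
\end{equation}
Consider one side $Y=Y_j^\pm$, and let $\pi_n$ be $dp_j^\pm$ for the chart in use when $n_Y=n$. Over a unit interval of $n_Y$, only finitely many changes of chart and marking of $Y$ can occur. Twists about $\gamma_j$ merely add integers to $p_j^\pm$. So for $|n'-n|\le1$, the difference $\pi_{n'}-\pi_n$ depends only on $X_Y$ and is $O(|X_Y|_n)$. Define
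\[
\theta_j^\pm(X)=\pi_0(X)+\sum_{n\ge0}(\pi_{n+1}-\pi_n)(X_Y^s).
\]
Summing the geometric series in \eqref{ed} gives $\pi_n-\theta_j^\pm=O(|X_Y|_n)$. So $\theta_j=\theta_j^+-\theta_j^-$ satisfies \eqref{center}.

Now realize $X_Y$ on each piece by a variation as in Lemma \ref{chart}. It changes the area at the rate $O(|X_Y|_t)$, and is a Killing field on the cusps and necks. On the $j$th neck, the fields from the two sides differ by the horizontal translation $dc_{j,t}(X)+O(|X|_t)$. Interpolating between them changes the area by the flux of this translation. Hence
\begin{equation}\label{first}
\xi_t(X)=\sum_j\langle a_j(t),\theta_j(X)\rangle+O(|X|_t).
\end{equation}

\smallskip\noindent\textbf{Step 3: choosing a time interval.}
Fix a large integer $m$, and then a much larger $T$. From now on, constants do not depend on $m$ or $T$. We claim that there are $[t_1,t_2]\subset[T/2,T]$ and a nonempty set $I$ of pieces such that:
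\begin{itemize}
\item for $Y\in I$, we have $n_Y(t_1)\ge\log^2T$ and $n_Y(t_2)-n_Y(t_1)\ge m$;
\item for $Y\notin I$, we have $n_Y(t_2)-n_Y(t_1)\le1$.
\end{itemize}
Let $k$ be the number of pieces, and divide $[T/2,T]$ into intervals of length $(k+1)m^k$. On at most $k(\log^2T+1)$ of them does some clock start below $\log^2T$ and advance by more than $1$. Choose any other interval. If some clock advances on it by an amount in $(1,m)$, cut it into $m$ parts on which that clock advances by at most $1$, and keep the longest. After at most $k$ repetitions no such clock is left. The remaining interval has length greater than $k$, so some clock advances by at least $m$. This proves the claim.

Let $J$ index the necks adjacent to a piece of $I$. Define $w\in\C^J$ by $w_j=a_j(t_1)-a_j(t_2)$. By \eqref{speed}, $y_j(t_2)-y_j(t_1)\ge m/C$ for $j\in J$. Since $m$ is large, \eqref{force} gives
\begin{equation}\label{w}
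\im w_j\ge\tfrac12|w_j|\ge T^{-3}/C\qquad(j\in J).
\end{equation}

\smallskip\noindent\textbf{Step 4: the contradiction.}
Write $\theta=(\theta_j)_{j\in J}$ and $c_t=(c_{j,t})_{j\in J}$. Put
\begin{align*}
\cK_I&=\{X\in\cK\cap T_\rho\cX_\Gamma:\ X_Y=0\text{ for }Y\notin I,\ \ \theta_j(X)=0\text{ for }j\notin J\},\\
\cK_I^{s}&=\{X\in\cK_I:\ X_Y^u=0\text{ for all }Y\}.
\end{align*}
There are only finitely many sets $I$, so the linear algebra on these spaces has uniform constants.

Let $X\in\cK_I^s$. Since $\xi_{t_1}(X)=\xi_{t_2}(X)$, estimates \eqref{first} and \eqref{ed} give
\[
|\langle w,\theta(X)\rangle|\le Ce^{-\mu\log^2T}|X|_0 .
\]
So the component of $w$ along $\theta(\cK_I^s)$ is smaller than any power of $1/T$. By \eqref{w}, there is a unit vector $w^*\perp\theta(\cK_I^s)$ within $T^{-2}$ of $w/|w|$.

On $\cK_I$, the functional $\langle w^*,\theta\rangle$ depends only on the components $X_Y^u$. So it is bounded by $C\sum_Y|X_Y^u|_0$, which by \eqref{ed} is at most $C|X|_t$ for every $t$. With \eqref{center} we obtain
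\begin{equation}\label{critical}
|\langle w^*,dc_t(X)\rangle|\le C|X|_t\qquad(X\in\cK_I,\ t\ge0).
\end{equation}

Apply Lemma \ref{sard} to the cells of Proposition \ref{cells}, with
\[
\pi=\big((\rho_Y)_{Y\notin I},(c_j)_{j\notin J}\big),\qquad r=(\rho_Y)_{Y\in I},\qquad c=(c_j)_{j\in J}.
\]
By Proposition \ref{cells}(3) and \eqref{center}, we have $T_\rho\cB\cap\ker d\pi\subset\cK_I$. On this space $|dr(X)|\asymp|X|_t$. So \eqref{critical} verifies the hypothesis of the lemma at every time, with bounded $\Lambda$.

For $t\in[t_1,t_2]$, the pieces outside $I$ use boundedly many markings. Also $\operatorname{Re}c_j$ is bounded by \eqref{force}. Hence $\pi$ takes boundedly many values at these times. We conclude that the numbers $\langle w^*,c_t(\rho)\rangle$, $t\in[t_1,t_2]$, lie in at most $C$ intervals of length at most $C$.

On the other hand, \eqref{force} and $y_j\le CT$ give
\[
\langle w^*,c_t(\rho)\rangle=\sum_{j\in J}\frac{\im w_j}{|w|}\,y_j(t)+O(1).
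\]
The sum is continuous in $t$, and by \eqref{w} it increases by at least $m/C$ on $[t_1,t_2]$. For large $m$ this is a contradiction. So $\cZ(S)/\Mod(S)$ is compact.

\smallskip\noindent\textbf{Step 5: the values of the area.}
Cover $\cZ(S)/\Mod(S)$ by finitely many compact boxes from Lemma \ref{chart}, and decompose the sets $V$ into $C^1$ cells. Their tangent spaces lie in the spaces $\cK$, and the differential of the area on them is $\xi$.

Lemma \ref{dich} now applies to every orbit in $\cZ(S)$. On the space $\cK$ of an orbit, $\xi$ is a fixed functional with $|\xi(X)|\le C|X|_t$ for all $t$. So it vanishes when $X^u=0$. It follows that
\[
|\xi(X)|\le C'|X^u|_0\le C''e^{-\mu t}|X|_t\qquad(X\in\cK).
\]
Apply Lemma \ref{sard} with $\pi$ constant, $r$ the coordinates and $c$ the area. For every $\Lambda>0$, each orbit contains a point that satisfies its hypothesis. So all values of the area lie in at most $C$ intervals of total length $C\Lambda$. Letting $\Lambda\to0$ shows that there are finitely many.
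\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $S$ be closed of genus $g$. A stable surface in $M$ that is not isolated gives a point of $\cZ(S)$. By Theorem \ref{compact} and Lemma \ref{complete}, its orbit foliates a covering space of $M$. By compactness, the fundamental group of each leaf is generated, at any base point, by loops of length at most some $C_g$. So at every point of $M$, the loops of length at most $C_g$ generate a nonelementary group. By the Margulis lemma, the injectivity radius of $M$ is everywhere at least some $\varepsilon_g>0$.

If $M$ is closed, its stable surfaces of genus $g$ have bounded area and second fundamental form. An infinite sequence of them would subconverge to one that is not isolated.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
(1) The sets $V$ in Step 5 have finitely many isolated points, and these account for finitely many orbits modulo $\Mod(S)$. By the curve selection lemma, every other point of $V$ lies on a nonconstant analytic curve in $V$. Each representation on it is discrete and faithful by Lemma \ref{complete}. Its manifold is filled by closed minimal surfaces, so it equals its convex core. Hence the group is doubly degenerate.

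(2) By Theorem \ref{main}, a least area fiber is isolated. Its lifts to the infinite cyclic cover are infinitely many points of $\cS(S)$ with one holonomy $\rho_\infty$. At each of them, either the first alternative of Lemma \ref{chart} holds, or $\cA(\rho_\infty,\cdot)$ has a strict local minimum. In both cases a nearby minimal surface exists for all $\rho$ near $\rho_\infty$. The holonomies of $Q(\varphi^{-n}R,\varphi^nR)$ converge to $\rho_\infty$ \cite[Chapter 3]{McM96}. So any given finite number of these surfaces persists for large $n$.
\end{proof}

\end{document}
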